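# The exact bound in the automorphism tower theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every infinite cardinal $\kappa$ we determine, in ZFC, the heights of the automorphism towers of centerless groups of cardinality $\kappa$. They are exactly the ordinals $\le\lambda_\kappa$, where $\lambda_\kappa$ is the ordinal height of the closure of $\mathcal P(\kappa)$ under set recursion. In particular there is a largest height. For countable groups it is the Kleene ordinal of ${}^3E$, which exceeds all the projective ordinals.

## 1. Introduction

The automorphism tower of a centerless group $G$ is defined by $G_0=G$ and $G_{\alpha+1}=\operatorname{Aut}(G_\alpha)$, with unions at limits. Its height $\tau(G)$ is the least $\alpha$ with $G_{\alpha+1}=G_\alpha$. For an infinite cardinal $\kappa$, let $\tau_\kappa$ be the least ordinal greater than $\tau(G)$ for all centerless $G$ of cardinality $\kappa$. The following was known about $\tau_\kappa$.

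* Thomas [T1, T2] proved that the tower terminates, that $\tau_\kappa<(2^\kappa)^+$ (also observed by Felgner), and that every ordinal below $\kappa^+$ is a height. He also showed that $\tau_\kappa<2^\kappa$ is consistent.
* Just, Shelah and Thomas [JST] showed, for uncountable $\kappa$, that arbitrarily large heights can be forced. Their method does not apply to countable groups.
* Shelah [Sh] proved in ZFC that $\tau_\kappa>2^\kappa$ if $\kappa$ is a singular strong limit cardinal of uncountable cofinality.
* Kaplan and Shelah [KS] gave definability-theoretic upper bounds. In particular, they bounded $\tau_{\aleph_0}$ by the closure ordinal of non-monotone first-order inductions over second-order arithmetic. Lücke [L] gave a bound in terms of admissible sets containing $\mathcal P(\kappa)$.
* Halevi and Kaplan [HK] recently constructed, for every $\kappa$, a group with $\tau(G)=\kappa^+$. This gave the first countable group with an uncountable tower. They note that they have no example with $\tau(G)>\kappa^+$ for general $\kappa$.

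We compute $\tau_\kappa$ exactly. Let $E(\mathcal P(\kappa))$ be the least transitive set that has $\mathcal P(\kappa)$ as an element and is closed under the $E$-recursive (set-recursive) functions of Normann [N1], recalled in §2. Put
$$\lambda_\kappa=E(\mathcal P(\kappa))\cap\mathrm{Ord}.$$
For $\kappa=\aleph_0$ this is a classical ordinal: the supremum of the lengths of the prewellorderings of the reals that are Kleene-recursive in ${}^3E$ and a real.

**Main Theorem.** *Let $\kappa$ be an infinite cardinal. An ordinal $\alpha$ is the height of the automorphism tower of a centerless group of cardinality $\kappa$ if and only if $\alpha\le\lambda_\kappa$. Thus*
$$\tau_\kappa=\lambda_\kappa+1 .$$

This is compatible with the independence results above, since $\lambda_\kappa$ depends on $\mathcal P(\kappa)$.

**Corollary 1.** *If a well-founded relation is definable with parameters over $H(\kappa^+)$, then some centerless group of cardinality $\kappa$ has height greater than its rank. In particular, heights greater than $\kappa^+$ occur for every $\kappa$, and some countable centerless group has height greater than all the projective ordinals $\boldsymbol\delta^1_n$.*

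Shelah [Sh, §0] compared $\tau_\kappa$ with two other ordinals. The first, $\tau^{\mathrm{nlg}}_\kappa$, is the least strict bound on the heights of normalizer towers of subgroups of size $\le\kappa$ in automorphism groups of structures of size $\kappa$. The second, $\delta_\kappa$, is the well-ordering number of $L_{\kappa^+,\omega}$. He asked whether these ordinals can differ, and mentioned $\tau_\kappa=\delta_\kappa$ as a natural conjecture.

**Corollary 2.** *For every infinite $\kappa$ we have $\delta_\kappa<\tau_\kappa^{\mathrm{nlg}}=\tau_\kappa$.*

**Corollary 3.** *The existence of a countable centerless $G$ with $\tau(G)>2^{\aleph_0}$ is consistent with arbitrarily large continuum, and follows from Martin's Maximum. It is also consistent that $\tau_{\aleph_0}=\tau_{\aleph_1}$.*

For the upper bound (§3), we show that the stage at which an element enters the tower is $E$-recursive in its type over $G$. For the lower bound, we make normalizer towers carry out all $E$-recursive computations. In §4 we construct a wreath product in which the timing of one tower decides whether another tower is run. In §5 we reduce certain pairs of groups of size $2^\kappa$ to groups of size $\kappa$ without changing the height. The computations are assembled in §§6–7.

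Wreath products were already used to lengthen towers in [T1, JST], and the idea of controlling $2^\kappa$ generators by $\kappa$ approximations comes from [Sh]. The value of $\tau_\kappa$ was suggested by an analogy with Normann's theorem on continuous functionals of transfinite type [N2].

## 2. Preliminaries

Fix $\kappa$, and write $\mathbb E=E(\mathcal P(\kappa))$ and $\lambda=\lambda_\kappa$. Symmetric groups carry the topology of pointwise convergence. The symbol $\bigoplus$ denotes the restricted direct product.

### Normalizer towers

A *pair* $(A,K)$ consists of a group $A$ and a subgroup $K$. Its normalizer tower is given by $N^0(K)=K$ and $N^{\alpha+1}(K)=N_A(N^\alpha(K))$, with unions at limits. Its *height* $h(A,K)$ is the least $\alpha$ with $N^{\alpha+1}(K)=N^\alpha(K)$. The pair is a *clock of length $\alpha$* if $\alpha$ is the least ordinal with $N^\alpha(K)=A$.

Normalizer towers commute with preimages under surjective homomorphisms. The tower of a direct sum of pairs is computed coordinatewise. Hence the height of a direct sum is the supremum of the heights, and a direct sum of clocks is a clock.

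We use two known results.

**Fact A** ([KS, §3]). *Let $G$ be centerless and let $G_\infty$ be the last term of its tower. Then $N_{G_\infty}(G_\alpha)=G_{\alpha+1}$ for all $\alpha$. Each $g\in G_\infty$ is determined by its type*
$$\operatorname{tp}(g)=\{w\in G*\langle x\rangle: w(g)=1\}.$$

**Fact B** ([JST, Lemma 1.8]; in this form [HK, Fact 2.1]). *If $P$ is a closed subgroup of $\operatorname{Sym}(\kappa)$ and $H\le P$ has size $\le\kappa$, then there is a centerless group $G$ of cardinality $\kappa$ with $\tau(G)=h(P,H)$.*

### Set recursion

The relation $\{e\}(\bar a)=b$, for indices $e\in\omega$ and sets $\bar a=(a_1,\dots,a_n)$, is generated inductively by six schemes:

* (E1) $\{e\}(\bar a)=a_i$.
* (E2) $\{e\}(\bar a)=a_i\setminus a_j$.
* (E3) $\{e\}(\bar a)=\{a_i,a_j\}$.
* (E4) $\{e\}(\bar a)=\bigcup_{y\in a_1}\{c\}(y,a_2,\dots,a_n)$.
* (E5) $\{e\}(\bar a)=\{c\}(\{d_1\}(\bar a),\dots,\{d_m\}(\bar a))$.
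* (E6) $\{e\}(\bar a)=\{a_1\}(a_2,\dots,a_k)$, if $a_1$ is an index.

The index $e$ codes the scheme, the arity $n$, and the numbers $i,j,k,c,d_1,\dots,d_m$. The left side is defined only when all the computations on the right are defined. The partial functions $\{e\}$ are the *$E$-recursive* functions.

We use their basic closure properties ([N1], [Sa, Chapter X]). They include the rudimentary functions, and hence $\Delta_0$-separation. They are closed under definition by cases and under passing from $f$ to $a\mapsto\{f(y):y\in a\}$. They satisfy the recursion theorem, and so are closed under recursion along well-founded relations.

In particular, the rank function and the Mostowski collapse of a well-founded relation in $\mathbb E$ lie in $\mathbb E$. Thus Gödel's pairing function on $\kappa$ lies in $\mathbb E$, and so does $\mathcal P(\kappa\times\kappa)$. Collapsing the well-founded relations on $\kappa$ gives $H(\kappa^+)\in\mathbb E$. It follows that $\lambda$ is a limit ordinal greater than $\kappa^+$.

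## 3. The upper bound

**Theorem 3.1.** *If $G$ is centerless and $|G|\le\kappa$, then $\tau(G)\le\lambda$.*

*Proof.* We may assume that $G$ and $\mathcal W=G*\langle x\rangle$ belong to $H(\kappa^+)$. By Fact A we may identify each element of $G_\infty$ with its type. Then $G_\infty\subseteq H(\kappa^+)$, and every function $G\to G_\infty$ belongs to $H(\kappa^+)$. Below, "computable" means $E$-recursive in the parameters $G,\mathcal W,H(\kappa^+)\in\mathbb E$.

For a homomorphism $\psi:G\to G_\alpha$ and $b\in G_\alpha$, let $\operatorname{tp}_\psi(b)$ be the kernel of the homomorphism $\mathcal W\to G_\alpha$ that extends $\psi$ and sends $x$ to $b$. It is computable from $\psi$, $b$ and the group $(G_\alpha,\cdot)$.

*Step 1: the map $\alpha\mapsto(G_\alpha,\cdot)$ is computable.* If $\phi\in\operatorname{Aut}(G_\alpha)$, then $\operatorname{tp}(\phi(b))=\operatorname{tp}_\psi(b)$ for $\psi=\phi^{-1}|G$. So, given $(G_\alpha,\cdot)$, we compute $\operatorname{Aut}(G_\alpha)$ by forming the maps $b\mapsto\operatorname{tp}_\psi(b)$ for all homomorphisms $\psi\in H(\kappa^+)$ from $G$ to $G_\alpha$, and keeping those that are automorphisms. We then replace each automorphism by its type and transport the multiplication. This gives $(G_{\alpha+1},\cdot)$. At limits we take unions.

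*Step 2: conjugation.* Let $g\in G_\infty$ and $\epsilon=\pm1$. For $a\in G$,
$$\operatorname{tp}(g^\epsilon ag^{-\epsilon})=\{w: w(x^\epsilon ax^{-\epsilon})\in\operatorname{tp}(g)\},$$
so $g^\epsilon ag^{-\epsilon}$ is computable from $g$ and $a$.

Suppose that $\alpha$ is large enough that $gGg^{-1}\cup g^{-1}Gg\subseteq G_\alpha$. For $b\in G_\alpha$ we then have $\operatorname{tp}(g^\epsilon bg^{-\epsilon})=\operatorname{tp}_\psi(b)$, where $\psi(a)=g^{-\epsilon}ag^\epsilon$. So $g^\epsilon bg^{-\epsilon}$ is computable from $g,b,\alpha$, even if it lies outside $G_\alpha$.

*Step 3: ranks.* Let $r(g)$ be the least $\alpha$ with $g\in G_\alpha$. By the recursion theorem there is a partial computable function $f$ that behaves as follows. If $g\in G$, then $f(g)=0$. Otherwise it uses Step 2 to compute
$$\alpha_0=\sup\{f(g^\epsilon ag^{-\epsilon}):a\in G,\ \epsilon=\pm1\},$$
$$\alpha_{n+1}=\sup\bigl(\{\alpha_n\}\cup\{f(g^\epsilon bg^{-\epsilon}):b\in G_{\alpha_n},\ \epsilon=\pm1\}\bigr),$$
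and returns $\gamma+1$, where $\gamma=\sup_n\alpha_n$.

We prove $f(g)=r(g)$ by induction on $r(g)$. Let $r(g)=\beta+1$. Since $g$ normalizes $G_\beta$, induction on $n$ shows that every recursive call is made at an element of $G_\beta$ and that $\alpha_n\le\beta$. The choice of $\alpha_0$ ensures that Step 2 applies to each $\alpha_n$.

By construction $g$ normalizes $G_\gamma=\bigcup_nG_{\alpha_n}$. By Fact A, $g\in G_{\gamma+1}$. Hence $\gamma=\beta$, as required.

Therefore $r(g)\in\mathbb E$ for every $g\in G_\infty$, and $G_\infty=G_\lambda$. ∎

## 4. Locks

We will need the main construction both for ordinary pairs and for pairs that vary over an index set $\Omega$. The ordinary case is $|\Omega|=1$.

For a group $A$, let $A^*$ be the group of functions $\Omega\to A$ **with finite range**. Ideals of subsets of $\Omega$ are allowed to be improper. For $L\le A$ and an ideal $I$, put
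$$L[I]=\{f\in A^*:\{\nu:f(\nu)\notin L\}\in I\}.$$
Thus $L^*=L[\{\emptyset\}]$. For $K\le A^*$, define the ideal
$$\operatorname{full}(K)=\{S\subseteq\Omega:\text{every }f\in A^*\text{ supported in }S\text{ belongs to }K\}.$$
If $L\ne A$, then $\operatorname{full}(L[I])=I$. Moreover,
$$N^\alpha_{A^*}(L[I])=(N_A^\alpha(L))[I].\tag{1}$$

To check (1), note first that $(N(L))[I]$ normalizes $L[I]$. If $f\notin(N(L))[I]$, then $f$ takes some value $c\notin N(L)$ on a set outside $I$. Conjugating a suitable constant function by $f$ or $f^{-1}$ shows that $f$ does not normalize $L[I]$. Limit stages follow because ranges are finite.

Let $B$ be a group. A *lock* on $B$ is a triple $(L_i,A_i,K_i)$, where $L_i\le B$, $A_i$ is a group, and $K_i\le A_i^*$. Given a family of locks, form
$$U=\bigoplus_i\ \bigoplus_{B/L_i}A_i,\qquad A=U\rtimes B,$$
where $B$ permutes the summands by left multiplication on cosets. Then $A^*=U^*\rtimes B^*$. Let $\pi_i:U^*\to A_i^*$ be the coordinate at the trivial coset $L_i$. Put
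$$U_\alpha=\{u\in U^*:\pi_i(u)\in N^\alpha(K_i)\text{ for all }i\},$$
$$Z_\alpha=\bigcap_iL_i[\operatorname{full}(N^\alpha(K_i))]\le B^*.$$

**Lemma 4.1 (Lock lemma).** *For all $\alpha$ we have $N^\alpha_{A^*}(U_0)=U_\alpha\rtimes B_\alpha$, where*
$$B_0=1,\qquad B_{\alpha+1}=N_{B^*}(B_\alpha)\cap Z_\alpha,$$
*and unions are taken at limits.*

When $|\Omega|=1$, this says that the $i$th lock confines the top group to $L_i$ until the tower of $K_i$ reaches $A_i$.

*Proof.* The groups $Z_\alpha$ increase, so $B_\alpha\le Z_\alpha$ and the groups $B_\alpha$ increase. We use induction on $\alpha$. Limit stages are immediate, because an element of $U^*$ has only finitely many nontrivial coordinates.

For the successor step, suppose that $ub$ normalizes $U_\alpha\rtimes B_\alpha$, where $u\in U^*$ and $b\in B^*$. Then $ub$ normalizes $U_\alpha$. We claim that $b\in Z_\alpha$.

Fix $i$, and let $S=\{\nu:b(\nu)\notin L_i\}$. Let $f\in A_i^*$ be supported in $S$. Let $w\in U^*$ have coordinate $f$ at $(i,L_i)$ and trivial coordinates elsewhere. At each $\nu\in S$, conjugation by $b(\nu)^{-1}$ moves this coordinate away from the trivial coset. So every $\pi_j$ is trivial on $(ub)^{-1}w(ub)$, and this element belongs to $U_\alpha$. Hence $w\in U_\alpha$, that is, $f\in N^\alpha(K_i)$. Thus $S\in\operatorname{full}(N^\alpha(K_i))$, which proves the claim.

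It remains to compute the normalizer inside $U^*\rtimes Z_\alpha$. Let $F_i$ consist of the elements of $A_i^*$ whose support lies in $\operatorname{full}(N^\alpha(K_i))$. This is a normal subgroup of $A_i^*$ contained in $N^\alpha(K_i)$. For $b\in Z_\alpha$ and $u\in U^*$, we have $\pi_i(bub^{-1})\equiv\pi_i(u)$ modulo $F_i$. So $ub\mapsto((\pi_i(u)F_i)_i,b)$ is a surjective homomorphism
$$U^*\rtimes Z_\alpha\longrightarrow\Bigl(\bigoplus_iA_i^*/F_i\Bigr)\times Z_\alpha .$$
The group $U_\alpha\rtimes B_\alpha$ is the preimage of $\bigl(\bigoplus_iN^\alpha(K_i)/F_i\bigr)\times B_\alpha$. Its normalizer is therefore $U_{\alpha+1}\rtimes B_{\alpha+1}$. ∎

### A conditional gate

Take $|\Omega|=1$. Given three pairs $\mathbf A_i=(A_i,K_i)$, put
$$(B,L)=(A_3\times\mathbb Z/2,\ K_3\times\mathbb Z/2).$$
Let $\Gamma(\mathbf A_1,\mathbf A_2,\mathbf A_3)$ be the pair $(A,U_0)$ obtained from the two locks $(1,A_1,K_1)$ and $(L,A_2,K_2)$ on $B$.

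**Lemma 4.2.** *Let $\mathbf A_1,\mathbf A_2$ be clocks of lengths $a,b$.*

1. *If $b\le a$, then $\Gamma(\mathbf A_1,\mathbf A_2,\mathbf A_3)$ is a clock of length $a+1$, for every pair $\mathbf A_3$.*
2. *If $a<b$ and $\mathbf A_3$ is a clock of length $c$, then it is a clock of length $b+c$.*

*Proof.* We have $Z_\alpha=1$ for $\alpha<a$, $Z_\alpha=L$ for $a\le\alpha<b$, and $Z_\alpha=B$ for $\alpha\ge\max(a,b)$. Also $U_\alpha=U$ exactly when $\alpha\ge\max(a,b)$. In case 1, $B_a=1\ne B=B_{a+1}$. In case 2, $B_b=L$, and so $B_{b+\beta}=N_B^\beta(L)$ for all $\beta$. ∎

Using case 1 at successors and direct sums at limits, we obtain clocks of size $\le\kappa$ of every length below $\kappa^+$.

### Producing ideals

Now let $\Omega$ be arbitrary. Call $K\le A^*$ *pointwise* if there are subgroups $K_\nu\le A$ such that
$$K=\{f\in A^*:f(\nu)\in K_\nu\text{ for all }\nu\}.$$
If all the $K_i$ in a family of locks are pointwise, then so is $U_0$.

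**Lemma 4.3.** *Let $I$ be an ideal on $\Omega$ generated by at most $\kappa$ sets. There are a group $A$ of size $\le\kappa$, a subgroup $D\le A$ of index $2$, a pointwise $K\le A^*$, and $s<\kappa^+$ such that $N^s(K)=D[I]$.*

*Proof.* We use induction on the number $\mu$ of generators. If $\mu$ is finite, then $I$ is principal. Take $A=\mathbb Z/2$, $D=1$, $K=D[I]$ and $s=0$.

Suppose that $\mu$ is infinite, and enumerate the generators in order type $\mu$. For $\xi<\mu$, let $I_\xi$ be generated by those of index less than $\xi$. Then $I$ is the increasing union of the $I_\xi$. By induction there are witnesses $A_\xi,D_\xi,K_\xi,s_\xi$ for $I_\xi$. By (1), $N^{s_\xi+1}(K_\xi)=A_\xi^*$. Choose $t<\kappa^+$ greater than every $s_\xi$.

We first hold each $I_\xi$ for a prescribed time. That is, we find a group $A'_\xi$ of size $\le\kappa$ and a pointwise $K'_\xi\le (A'_\xi)^*$ such that
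$$\operatorname{full}(N^\alpha(K'_\xi))=\begin{cases}I_\xi&\text{if }t\le\alpha\le t+\xi,\\ \mathcal P(\Omega)&\text{if }\alpha>t+\xi.\end{cases}\tag{2}$$

Let $d$ satisfy $s_\xi+1+d=t+\xi+1$. Take clocks $(B,L)$ of length $d$ and $(C,M)$ of length $s_\xi$, both of size $\le\kappa$. Put the locks $(1,C,M^*)$ and $(L,A_\xi,K_\xi)$ on $B$. Then $Z_\alpha=1$ for $\alpha<s_\xi$, and $Z_{s_\xi}=L[I_\xi]$. For $\alpha>s_\xi$ we have $Z_\alpha=B^*$ and $U_\alpha=U^*$. By Lemma 4.1 and (1), stage $s_\xi+1+\beta$ of the tower is
$$U^*\rtimes(N^\beta(L))[I_\xi].$$
So $A'_\xi=U\rtimes B$ and $K'_\xi=U_0$ satisfy (2).

Now apply Lemma 4.1 again, with $B=\mathbb Z/2$ and the locks $(1,A'_\xi,K'_\xi)$ for $\xi<\mu$. Since $B^*$ is abelian, (2) gives
$$B_{t+\xi+1}=Z_{t+\xi}=\bigcap_{\xi\le\eta<\mu}1[I_\eta]=1[I_\xi].$$
At the limit $t+\mu$ we get $B_{t+\mu}=1[I]$ and $U_{t+\mu}=U^*$. So $A=U\rtimes B$, $D=U$, $K=U_0$ and $s=t+\mu$ are as required. ∎

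## 5. Compression

Let $|\Delta|=\kappa$. Call $Q\le\operatorname{Sym}(\Delta)$ *filtered* if it is the union of closed subsets $C_0\subseteq C_1\subseteq\cdots$ of $\operatorname{Sym}(\Delta)$ such that $1\in C_0$ and each product $C_mC_n$ lies in some $C_k$. A subgroup generated by a compact set is filtered. A *$K_\kappa$ set* is a union of at most $\kappa$ compact sets.

**Theorem 5.1.** *Let $Q\le\operatorname{Sym}(\Delta)$ be filtered, let $K\le Q$ be a $K_\kappa$ subgroup, and suppose that $h(Q,K)\ge\kappa^+$. Then there are a closed $P\le\operatorname{Sym}(\kappa)$ and $H\le P$ with $|H|\le\kappa$ such that $h(P,H)=h(Q,K)$.*

The proof has two steps, which use the same notation. Let $\Omega=\bigcup_n(\Delta^n\times\Delta^n)$, with the faithful action $g(\bar a,\bar b)=(\bar a,g\bar b)$ of $\operatorname{Sym}(\Delta)$. For $C\subseteq\operatorname{Sym}(\Delta)$, put
$$J(C)=\{(\bar a,g\bar a):g\in C,\ \bar a\in\Delta^{<\omega}\}.$$
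Then $gJ(C)=J(gC)$. Moreover,
$$\text{if $C$ is closed and $g\notin C$, then $J(\{g\})\setminus J(C)$ is infinite.}\tag{3}$$
Indeed, some tuple $\bar a$ distinguishes $g$ from all members of $C$, and so does every extension of $\bar a$.

For a discrete group $A$ of size $\le\kappa$, the wreath product $A^\Omega\rtimes\operatorname{Sym}(\Delta)$ acts on $A\times\Omega$ by
$$fg\cdot(a,\nu)=(f(g\nu)a,\ g\nu).$$
This identifies the wreath product, with its product topology, with a closed subgroup of $\operatorname{Sym}(A\times\Omega)\cong\operatorname{Sym}(\kappa)$.

In both steps, a "diagonal" subgroup temporarily keeps the permutations of $\Delta$ out of the tower. A one-step version of this device appears in [JST, §1].

**Lemma 5.2.** *Under the hypotheses of Theorem 5.1, there are a filtered $\hat Q\le\operatorname{Sym}(\kappa)$ and a relatively closed subgroup $\hat K\le\hat Q$ with $h(\hat Q,\hat K)=h(Q,K)$.*

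*Proof.* Write $K=\bigcup\mathcal C$, where $\mathcal C$ is a family of at most $\kappa$ compact sets that is closed under finite unions and products. Let $I$ be the ideal generated by the sets $J(C)$ for $C\in\mathcal C$.

The stabilizer of $I$ is $K$. It contains $K$ because $\mathcal C$ is closed under products. Conversely, if $gI=I$, then $J(\{g\})=gJ(\{1\})\subseteq J(C)$ for some $C\in\mathcal C$, and $g\in C$ by (3).

Apply Lemma 4.3 to $I$, obtaining $A_1,D,K_1,s$. Take a clock $(B,L)$ of length $s$ and size $\le\kappa$, and put
$$A_2=\bigoplus_{\Omega}B,\qquad K_2=\{f\in A_2^*:f(\nu)_\nu\in L\text{ for all }\nu\}.$$
The map $f\mapsto(f(\nu)_\nu)_\nu$ is a surjective homomorphism $A_2^*\to\bigoplus_\Omega B$. Hence
$$N^\alpha(K_2)=\{f\in A_2^*:f(\nu)_\nu\in N^\alpha(L)\text{ for all }\nu\}.$$

Put $A=A_1\times A_2$, $\hat Q=A^*\rtimes Q$ and $\hat K=K_1\times K_2$. If $(C_n)$ filters $Q$, then the closed sets
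$$\{fg:|f(\Omega)|\le n+1,\ g\in C_n\}$$
filter $\hat Q$. Since $\hat K$ is pointwise, it is closed in $\hat Q$.

For $M\le A_2^*$, let $R(M)$ be the set of $(\nu,\nu')\in\Omega^2$ such that $\{f(\nu)_{\nu'}:f\in M\}\ne B$. Conjugating $M$ by an element of $A^*$ does not change $R(M)$. Conjugating by $g\in Q$ replaces each $(\nu,\nu')$ by $(g\nu,\nu')$. For $\alpha<s$, the set $R(N^\alpha(K_2))$ is the diagonal. So every element of $\hat Q$ that normalizes $N^\alpha(K_2)$ lies in $A^*$.

Thus, through stage $s$, the tower of $\hat K$ in $\hat Q$ is its tower in $A^*$. In particular,
$$N^s(\hat K)=D[I]\times A_2^*.$$
This subgroup is normal in $A^*$, and $g\in Q$ conjugates $D[I]$ to $D[gI]$. So its normalizer is $A^*\rtimes K$. Consequently, for all $\beta$,
$$N^{s+1+\beta}(\hat K)=A^*\rtimes N_Q^\beta(K).$$
Since $s<\kappa^+\le h(Q,K)$, the height is $s+1+h(Q,K)=h(Q,K)$. ∎

*Proof of Theorem 5.1.* By Lemma 5.2, it suffices to prove the conclusion for a filtered group $Q=\bigcup_nC_n$ and a relatively closed subgroup $K$, not necessarily $K_\kappa$. Let $\bar K$ be the closure of $K$ in $\operatorname{Sym}(\Delta)$, so that $K=Q\cap\bar K$. Put $J_n=J(C_n)$.

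Write $S_3=\mathbb F_3\rtimes\{\pm1\}$. Let $D_8$ be the dihedral group of order $8$, and let $\mathbb F_2^{(\Omega)}$ be the vector space with basis $(e_\nu)_{\nu\in\Omega}$. Set
$$V_1=S_3^\Omega,\qquad V_2=D_8^\Omega,\qquad V_3=(\mathbb F_2^{(\Omega)})^\Omega,$$
$$P=(V_1\times V_2\times V_3)\rtimes\operatorname{Sym}(\Delta).$$
This is a wreath product of the kind described above, so it is a closed subgroup of $\operatorname{Sym}(\kappa)$. Let $H=H_1\times H_2\times H_3$, where $H_i\le V_i$ is defined as follows.

* $H_1=\mathbb F_3^{(\Omega)}\rtimes\langle\epsilon_n:n<\omega\rangle$. Here $\mathbb F_3^{(\Omega)}$ consists of the finitely supported vectors, and $\epsilon_n$ is $-1$ on $J_n$ and $1$ elsewhere.
* $H_2=\bigoplus_\nu M_\nu$. Here $M_\nu$ is a fixed noncentral subgroup of order $2$ if $\nu\in J(\bar K)$, and $M_\nu=D_8$ otherwise.
* $H_3=\bigoplus_\nu\langle e_\nu\rangle$, with $\langle e_\nu\rangle$ placed in coordinate $\nu$.

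Then $|H|\le\kappa$. Each $V_i$ is normal in $P$. So an element normalizes a product of subgroups of the $V_i$ if and only if it normalizes each factor.

*First stage.* An element that normalizes $H_3$ has trivial component in $\operatorname{Sym}(\Delta)$. The group $\{\pm1\}^\Omega$ normalizes $H_1$. A vector $v\in\mathbb F_3^\Omega$ normalizes $H_1$ if and only if every $v-\epsilon_nv$ has finite support. This means that $v$ belongs to
$$W=\{v\in\mathbb F_3^\Omega:\operatorname{supp}(v)\cap J_n\text{ is finite for all }n\}.$$
Putting $T=W\rtimes\{\pm1\}^\Omega$, we obtain
$$N^1(H)=T\times\prod_\nu N_{D_8}(M_\nu)\times V_3 .$$

*The stabilizer of $W$ in $\operatorname{Sym}(\Delta)$ is $Q$.* If $g\in Q$, then each $g^{\pm1}J_n$ lies in some $J_m$, so $gW=W$. If $g\notin Q$, use (3) to choose distinct points $\nu_n\in J(\{g\})\setminus J_n$. The indicator $v$ of $\{\nu_n:n<\omega\}$ lies in $W$. But $g^{-1}v$ has infinite support contained in $J(\{1\})\subseteq J_0$, so $g^{-1}v\notin W$.

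*The normalizer of $T$.* The group $T$ is self-normalizing in $V_1$, since the commutator of $v\in\mathbb F_3^\Omega$ with the constant $-1$ is $2v$. An element of $P$ that normalizes $T$ also normalizes $W=T\cap\mathbb F_3^\Omega$. Since $W$ is normal in $V_1$, its component in $\operatorname{Sym}(\Delta)$ lies in $Q$. Finally, $Q$ normalizes $T$. Hence
$$N_P(T)=T'\rtimes Q,\qquad\text{where }T'=T\times V_2\times V_3.\tag{4}$$

*Second stage.* The group $N_{D_8}(M_\nu)$ is a fixed subgroup of index $2$ for $\nu\in J(\bar K)$, and is $D_8$ otherwise. By (3), the stabilizer of $J(\bar K)$ is $\bar K$. So the normalizer of $\prod_\nu N_{D_8}(M_\nu)$ in $P$ is $(V_1\times V_2\times V_3)\rtimes\bar K$. Together with (4), this gives $N^2(H)=T'\rtimes K$.

*Later stages.* For any $M\le Q$ we have $(T'\rtimes M)\cap V_1=T$. By (4), the normalizer of $T'\rtimes M$ is therefore $T'\rtimes N_Q(M)$. Hence, for all $\beta$,
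$$N_P^{2+\beta}(H)=T'\rtimes N_Q^\beta(K).$$
So $h(P,H)=2+h(Q,K)=h(Q,K)$. ∎

## 6. From circuits to groups

A *circuit* is a set $X$ of nodes. Each node is either a *sup node*, which has a set of inputs in $X$, or a *conditional node*, which has an ordered triple of inputs in $X$. The input relation need not be well founded.

The *value* function is the least partial function $v:X\to\mathrm{Ord}$ obeying the following rules.

* (V1) If $x$ is a sup node and all its inputs have values, then $v(x)$ is the supremum of those values.
* (V2) If $x$ has inputs $(p,q,r)$ and $v(q)\le v(p)$, then $v(x)=v(p)+1$. Here $r$ need not have a value.
* (V3) If $x$ has inputs $(p,q,r)$, if $v(p)<v(q)$, and if $r$ has a value, then $v(x)=v(q)+v(r)$.

A *space* is a topological sum of at most $\kappa$ pieces, each of the form $(2^\kappa)^n$ with $n\ge0$. Finite products of spaces, and sums of at most $\kappa$ spaces, are spaces. A subset of a space is *tame* if its intersection with each piece is a finite Boolean combination of closed sets. Tame sets are $K_\kappa$, because an open subset of a piece is a union of at most $\kappa$ clopen sets.

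Regard a circuit as a relational structure. It has a unary predicate for the sup nodes and four binary relations: "is an input of the sup node", and "is the $i$th input of the conditional node" for $i=1,2,3$. The circuit is *tame* if $X$ is a space and these relations are tame.

**Theorem 6.1.** *Let $X$ be a tame circuit. There are pairs $\mathbf A_x$, for $x\in X$, with the following properties.*

1. *If $x$ has a value, then $\mathbf A_x$ is a clock of length $v(x)$.*
2. *For every tame $Y\subseteq X$, there are a filtered $Q\le\operatorname{Sym}(\kappa)$ and a $K_\kappa$ subgroup $K\le Q$ with $h(Q,K)=\sup_{x\in Y}h(\mathbf A_x)$.*

*Proof.* We construct pairs satisfying
$$\mathbf A_x\cong\begin{cases}\bigoplus_{y\text{ an input of }x}\mathbf A_y&\text{if $x$ is a sup node},\\ \Gamma(\mathbf A_p,\mathbf A_q,\mathbf A_r)&\text{if $x$ has inputs }(p,q,r).\end{cases}\tag{5}$$
Part 1 then follows from Lemma 4.2, by induction on the definition of $v$.

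An *embedding* $(A,K)\to(A',K')$ is an injective homomorphism under which the preimage of $K'$ is $K$. It induces an equivariant injection $A/K\to A'/K'$ that preserves the trivial coset. It follows that $\Gamma$ is a functor on pairs and embeddings, as is the direct sum. Both functors commute with directed unions, since an element of the output involves only finitely many elements and cosets from the inputs.

For finite $F\subseteq X$ and $n<\omega$, define finite pairs $\mathbf A_x^{F,n}$ as follows. If $n=0$ or $x\notin F$, take the trivial pair. Otherwise apply the right side of (5) to the pairs $\mathbf A_y^{F,n-1}$.

By induction on $n$, functoriality gives a commuting system of embeddings $\mathbf A_x^{F,n}\to\mathbf A_x^{F',n'}$ for $F\subseteq F'$ and $n\le n'$. Let $\mathbf A_x$ be its direct limit. Then (5) holds, because the functors commute with directed unions.

For part 2, add $Y$ to the structure as a unary predicate, and put $(A,L)=\bigoplus_{x\in Y}\mathbf A_x$. For $\sigma\in X^n$ with range $F$, put
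$$(A^\sigma,L^\sigma)=\bigoplus_{x\in Y}\mathbf A_x^{F,n}.$$
These finite pairs embed in $(A,L)$ and exhaust it.

The construction of $(A^\sigma,L^\sigma)$ uses only $n$ and the substructure induced on $F$. So if $\sigma$ and $\sigma'$ have the same quantifier-free type, the corresponding pairs are canonically isomorphic. These isomorphisms commute with the embeddings coming from subsequences. Choose surjections $e_\sigma:\omega\to A^\sigma$ compatible with the canonical isomorphisms, by making one choice for each type.

Let $\Sigma$ be the one-point compactification of the space $X^{<\omega}\times\omega$. It is compact, Hausdorff and zero-dimensional, and has at most $\kappa$ clopen sets. Let $Q$ be the abstract free group on $\Sigma$. Define a surjective homomorphism $\phi:Q\to A$ by
$$\phi(\sigma,j)=e_\sigma(j),\qquad\phi(\infty)=1,$$
and put $K=\phi^{-1}(L)$. Then
$$h(Q,K)=h(A,L)=\sup_{x\in Y}h(\mathbf A_x).$$

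For each finite clopen partition $\Pi$ of $\Sigma$, the group $Q$ maps onto the free group on $\Pi$, and so acts on it by left multiplication. Let $\Delta$ be the disjoint union of these free groups, together with $\kappa$ fixed points. The action of $Q$ on $\Delta$ is faithful, because some partition separates the distinct letters of any given reduced word. The resulting map $\Sigma\to\operatorname{Sym}(\Delta)$ is continuous. So $Q$ is generated by a compact set, and is filtered.

It remains to show that $K$ is $K_\kappa$. Fix a group word $w$ and numbers $j_1,\dots,j_m,n_1,\dots,n_m$. Consider the elements
$$w\bigl(\infty,(\sigma_1,j_1),\dots,(\sigma_m,j_m)\bigr),\qquad\sigma_i\in X^{n_i}.\tag{6}$$
Let $\sigma$ be the concatenation of the $\sigma_i$. Whether (6) belongs to $K$ is decided inside $(A^\sigma,L^\sigma)$, and depends only on the quantifier-free type of $\sigma$. The language is finite and relational, so the set of $\sigma$ for which (6) belongs to $K$ is tame, hence $K_\kappa$. The element (6) depends continuously on $\sigma$. There are only countably many choices of $w,\bar j,\bar n$, so $K$ is $K_\kappa$. ∎

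## 7. A circuit for set recursion

**Theorem 7.1.** *There is a tame circuit in which every ordinal below $\lambda$ is a value.*

We first translate set recursion into a calculus of truth values, using terms as names for sets. We then encode truth values by ordinals.

### Terms and formulas

The *terms* are generated as follows. There are constants $\dot\xi$ for $\xi<\kappa$, constants $\hat a$ for $a\subseteq\kappa$, and one further constant $\mathbf p$. If $e$ is an index of arity $n$ and $t_1,\dots,t_n$ are terms, then $[e](t_1,\dots,t_n)$ is a term.

The *atomic formulas* are $\bot$, $\mathsf M(u,t)$, $\mathsf{In}(u,t)$ and $\mathsf{Out}(u,t)$, for terms $u,t$. *Formulas* are the finite expressions built from these using $\neg$ and $\&$. We use the abbreviations
$$\top=\neg\bot,\qquad\mathsf{Eq}(t,t')=\neg\mathsf{Out}(t,t')\ \&\ \neg\mathsf{Out}(t',t).$$
The intended meaning of $\mathsf M(u,t)$ is that $u$ is one of the designated names for elements of $t$. The intended meanings of $\mathsf{In}$ and $\mathsf{Out}$ are $\in$ and $\not\subseteq$.

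Each atomic formula has a set of formulas called its *disjuncts*.

* $\bot$ has none.
* $\mathsf{In}(u,t)$ has the disjuncts $\mathsf M(w,t)\,\&\,\mathsf{Eq}(u,w)$, for all terms $w$.
* $\mathsf{Out}(t,t')$ has the disjuncts $\mathsf M(w,t)\,\&\,\neg\mathsf{In}(w,t')$, for all terms $w$.

The disjuncts of $\mathsf M(u,t)$ are given in the following table. An entry "$\top$ if …" means that there are no disjuncts when the condition fails.

| $t$ | disjuncts of $\mathsf M(u,t)$ |
|---|---|
| $\dot\xi$ | $\top$ if $u=\dot\eta$ for some $\eta<\xi$ |
| $\hat a$ | $\top$ if $u=\dot\eta$ for some $\eta\in a$ |
| $\mathbf p$ | $\top$ if $u=\hat a$ for some $a\subseteq\kappa$ |
| $[e](\bar t)$, scheme (E1) | $\mathsf M(u,t_i)$ |
| $[e](\bar t)$, scheme (E2) | $\mathsf M(u,t_i)\,\&\,\neg\mathsf{In}(u,t_j)$ |
| $[e](\bar t)$, scheme (E3) | $\top$ if $u$ is the term $t_i$ or the term $t_j$ |
| $[e](\bar t)$, scheme (E4) | $\mathsf M(w,t_1)\,\&\,\mathsf M(u,[c](w,t_2,\dots,t_n))$, for all terms $w$ |
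| $[e](\bar t)$, scheme (E5) | $\mathsf M(u,[c]([d_1](\bar t),\dots,[d_m](\bar t)))$ |
| $[e](\bar t)$, scheme (E6) | $\mathsf{Eq}(t_1,\dot c)\,\&\,\mathsf M(u,[c](t_2,\dots,t_k))$, for all indices $c$ of arity $k-1$ |

Truth values are assigned inductively by the following rules. A formula *converges* if it receives a truth value.

* An atomic formula converges once all its disjuncts converge. It is true if and only if one of them is true. It *uses* all its disjuncts.
* $\neg\psi$ converges once $\psi$ does, with the opposite truth value. It uses $\psi$.
* If $\psi$ is false, then $\psi\,\&\,\chi$ is false and uses only $\psi$. If $\psi$ is true and $\chi$ converges, then $\psi\,\&\,\chi$ has the truth value of $\chi$ and uses both.

By $\in$-recursion on $a$, say that a term $t$ *represents* the set $a$ if the following hold:

* $\mathsf M(u,t)$ converges for every term $u$;
* every $u$ with $\mathsf M(u,t)$ true represents an element of $a$;
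* every element of $a$ is represented by some such $u$.

**Lemma 7.2.** *Every element of $\mathbb E$ is represented by a term.*

*Proof.* Suppose that $t,t'$ represent $a,a'$. Then $\mathsf{Eq}(t,t')$ converges, and it is true if and only if $a=a'$. This follows from extensionality, by induction on the maximum of the ranks of $a$ and $a'$. Indeed, when $\mathsf{Eq}(t,t')$ is unfolded through $\mathsf{Out}$ and $\mathsf{In}$, the rule for $\&$ ensures that $\mathsf{Eq}$ is used again only on terms representing elements of $a\cup a'$. It follows that $\mathsf{In}(t,t')$ also converges, and is true if and only if $a\in a'$.

We claim that if $\{e\}(\bar a)=b$ and each $t_i$ represents $a_i$, then $[e](\bar t)$ represents $b$. The proof is by induction on the computation, for all choices of $\bar t$ at once.

* Schemes (E1) and (E3) are immediate. Scheme (E2) follows from the correctness of $\mathsf{In}$.
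* In (E4), the second conjunct is used only when $\mathsf M(w,t_1)$ is true. Then $w$ represents some $y\in a_1$, and by induction $[c](w,t_2,\dots,t_n)$ represents $\{c\}(y,a_2,\dots,a_n)$. Every $y\in a_1$ occurs in this way. So all the disjuncts converge, and $[e](\bar t)$ represents the union.
* In (E5), apply the induction hypothesis first to the $d_i$ and then to $c$.
* In (E6), all the formulas $\mathsf{Eq}(t_1,\dot c)$ converge, because $\dot c$ represents $c$. Only the one with $c=a_1$ is true, and the induction hypothesis applies to this $c$.

The terms $\dot\xi,\hat a,\mathbf p$ represent $\xi,a,\mathcal P(\kappa)$, directly from the table. So the represented sets form a transitive class that contains $\mathcal P(\kappa)$ and is closed under $E$-recursion. This class includes $\mathbb E$. ∎

### The circuit

The nodes are the finite expressions built from the symbols $0,\varphi^-,\varphi^+,\varphi^\circ$, for formulas $\varphi$, by a ternary operation $\langle p,q,r\rangle$. The symbols are sup nodes. The expression $\langle p,q,r\rangle$ is a conditional node with inputs $(p,q,r)$. We write
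$$p+1=\langle p,0,0\rangle,\qquad p\oplus q=\langle0,p,q\rangle,\qquad\varphi\,?\,q=\langle\varphi^-,\varphi^+,q\rangle .$$

The node $0$ has no inputs, so its value is $0$. Hence $v(p+1)=v(p)+1$, and $v(p\oplus q)=v(p)+v(q)$ when $v(p)>0$. Put $p\cdot1=p$ and $p\cdot(n+1)=(p\cdot n)\oplus p$.

The inputs of the other sup nodes are as follows. A sup node that is not listed has no inputs.

* If $\varphi=\neg\psi$, then $\varphi^-$ has the single input $\psi^++1$, and $\varphi^+$ has the single input $(\psi^-+1)+1$.
* If $\varphi=\psi\,\&\,\chi$, then $\varphi^\pm$ has the single input $(\psi\,?\,\chi^\pm)+1$.
* If $\varphi$ is atomic, let $\psi$ range over its disjuncts. Then:
  * $\varphi^\circ$ has as inputs $0+1$ and all the nodes $\psi^-+1$;
  * $\varphi^-$ has as inputs the nodes $\varphi^\circ\cdot n$ for $1\le n<\omega$;
  * $\varphi^+$ has as inputs $\varphi^-$ and all the nodes $\psi\,?\,(\varphi^-+1)$.

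**Lemma 7.3.** *If $\varphi$ converges, then $\varphi^-$ and $\varphi^+$ have values. Writing $|\varphi|=v(\varphi^-)$, we have*
$$v(\varphi^+)=\begin{cases}|\varphi|+1&\text{if $\varphi$ is true},\\|\varphi|&\text{if $\varphi$ is false}.\end{cases}$$
*Moreover, $|\psi|<|\varphi|$ whenever $\varphi$ uses $\psi$.*

*Proof.* We use induction on the assignment of truth values. Suppose that the lemma holds for a convergent formula $\psi$. If $\psi$ is false, then $v(\psi\,?\,q)=|\psi|+1$, whether or not $q$ has a value. If $\psi$ is true and $q$ has a value, then $v(\psi\,?\,q)=|\psi|+1+v(q)$.

Let $\varphi=\neg\psi$. Then $v(\varphi^+)=|\psi|+2$. The value $|\varphi|$ is $|\psi|+2$ if $\psi$ is true, and $|\psi|+1$ if $\psi$ is false.

Let $\varphi=\psi\,\&\,\chi$. If $\psi$ is false, both $\varphi^-$ and $\varphi^+$ have value $|\psi|+2$. If $\psi$ is true, then $v(\varphi^\pm)=|\psi|+1+v(\chi^\pm)+1$.

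Finally, let $\varphi$ be atomic, and put $\theta=v(\varphi^\circ)\ge1$. Then $|\varphi|=\theta\cdot\omega$. Each disjunct $\psi$ satisfies $|\psi|+1\le\theta$, so $|\psi|+1+|\varphi|=|\varphi|$. Hence $\psi\,?\,(\varphi^-+1)$ has value $|\varphi|+1$ if $\psi$ is true, and value at most $|\varphi|$ if $\psi$ is false. Taking the supremum gives the result. ∎

*Proof of Theorem 7.1.*

*The circuit is tame.* The *shape* of a node is obtained by replacing each occurrence of a constant $\hat a$ by a blank. There are $\kappa$ shapes. The nodes of a shape with $n$ blanks form a copy of $(2^\kappa)^n$, so the set of nodes is a space. Whether a node is a sup node depends only on its shape.

Fix two shapes, with entries $a_1,\dots,a_m$ altogether. On these shapes, each input relation is a finite Boolean combination of conditions $a_i=a_j$ and $\xi\in a_i$. This is seen by inspecting the definitions. No quantifier over subsets of $\kappa$ arises, because any term $w$ or formula $\psi$ that indexes an input occurs in that input. The conditions $a_i=a_j$ and $\xi\in a_i$ are closed, so the circuit is tame.

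*The values have no bound below $\lambda$.* Suppose that $t$ represents $a$ and that $\mathsf M(u,t)$ is true. There is a chain of uses from $\mathsf{Eq}(t,t)$, through $\mathsf{Out}(t,t)$ and $\mathsf{In}(u,t)$, to $\mathsf{Eq}(u,u)$. By Lemma 7.3 and induction on $a$,
$$|\mathsf{Eq}(t,t)|\ge\operatorname{rank}(a).$$
By Lemma 7.2, this applies to every ordinal $a<\lambda$.

*There are no gaps.* Suppose that $\alpha<\lambda$ is the least ordinal that is not a value. Among the nodes with value greater than $\alpha$, choose a node $x$ that receives its value at the earliest stage of the induction. The input values used to obtain $v(x)$ are then all less than $\alpha$.

Rules (V1) and (V2) would give $v(x)\le\alpha$. So (V3) applies, and $v(x)=b+c$ with $0<b<\alpha$ and $c<\alpha$. Thus $\alpha=b+c'$ for some $c'<c$. Both $b$ and $c'$ are values, by the minimality of $\alpha$. Applying $\oplus$ shows that $\alpha$ is a value, a contradiction. ∎

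## 8. Proofs of the main results

**Proof of the Main Theorem.** By Theorem 3.1, no height exceeds $\lambda$. Every ordinal below $\kappa^+$ is a height by [T1].

Let $X$ be the circuit of Theorem 7.1. If $\kappa^+\le\alpha<\lambda$, choose a node $x$ of value $\alpha$ and apply Theorem 6.1 with $Y=\{x\}$. This gives a filtered group $Q$ and a $K_\kappa$ subgroup $K$ with $h(Q,K)=\alpha$. Theorem 5.1 and Fact B then give a centerless group $G$ of cardinality $\kappa$ with $\tau(G)=\alpha$.

Taking $Y=X$ instead gives $h(Q,K)\ge\lambda$, and hence a centerless group $G$ of cardinality $\kappa$ with $\tau(G)\ge\lambda$. By Theorem 3.1, $\tau(G)=\lambda$. ∎

**Proof of Corollary 1.** A relation definable over $H(\kappa^+)$ belongs to $\mathbb E$ by $\Delta_0$-separation. If it is well founded, its rank belongs to $\mathbb E$, and so is less than $\lambda$. Projective relations are definable over $H(\omega_1)$. ∎

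**Proof of Corollary 2.** Fact B gives $\tau^{\mathrm{nlg}}_\kappa\le\tau_\kappa$. The proof of the Main Theorem produces a closed $P\le\operatorname{Sym}(\kappa)$ and a subgroup $H$ of size $\le\kappa$ with $h(P,H)=\lambda$. So equality holds.

To prove $\delta_\kappa<\lambda$, let $\Psi$ be the set of $L_{\kappa^+,\omega}$-sentences in $H(\kappa^+)$ all of whose models are well ordered by a distinguished symbol $<$. It suffices to find one ordinal below $\lambda$ that bounds the order types of all models of all $\psi\in\Psi$. By the Löwenheim–Skolem theorem, $\Psi$ is definable over $H(\kappa^+)$.

Consider the triples $(\psi,M,a)\in H(\kappa^+)$ with $\psi\in\Psi$, $M\models\psi$ and $a\in M$. Put $(\psi,M',b)\prec(\psi,M,a)$ if there is an embedding $j:M\to M'$, elementary for the fragment generated by $\psi$, such that $b<j(a)$.

This relation is well founded, since the direct limit along a descending sequence would be an ill-founded model of $\psi$. It is definable over $H(\kappa^+)$, so its rank $\rho$ is less than $\lambda$.

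Now let $M^*\models\psi$ with $\psi\in\Psi$. Let $M$ be a fragment-elementary submodel of $M^*$ of size $\le\kappa$, and let $a\in M$. For each $b<a$ in $M^*$, there is another such submodel containing $M\cup\{b\}$. By induction on $a$, every copy of $(\psi,M,a)$ in $H(\kappa^+)$ therefore has rank at least the position of $a$ in $M^*$. So $M^*$ has order type at most $\rho$. ∎

**Proof of Corollary 3.** Harrington [Ha] showed that a projective well-ordering of the reals is consistent with arbitrarily large continuum. Woodin [W] showed that Martin's Maximum implies $\boldsymbol\delta^1_2=\aleph_2=2^{\aleph_0}$. In both cases Corollary 1 gives a countable centerless group with $\tau(G)>2^{\aleph_0}$.

For the last assertion, assume $\mathrm{MA}_{\aleph_1}$ and $\omega_1=\omega_1^L$. There is then an almost disjoint sequence $(a_\xi)_{\xi<\omega_1}$ of infinite subsets of $\omega$ that is definable over $H(\omega_1)$. By almost disjoint coding [MS], every subset of $\omega_1$ has the form $\{\xi:x\cap a_\xi\text{ is infinite}\}$ for some $x\subseteq\omega$. Hence $\mathcal P(\omega_1)\in E(\mathcal P(\omega))$. Since also $\mathcal P(\omega)\in E(\mathcal P(\omega_1))$, the two closures coincide. By the Main Theorem, $\tau_{\aleph_0}=\tau_{\aleph_1}$. ∎
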